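\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}

\begin{document}

\title[$\JS$-stability, amenability and almost finiteness]{$\JS$-stability, amenability and almost finiteness for \'etale groupoids}
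\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reduced crossed product of a compact metrizable space by a bi-exact group can be $\JS$-stable only if the action is amenable. For minimal topologically free actions of non-elementary hyperbolic groups, $\JS$-stability is therefore equivalent to nuclearity. For free groups we prove a norm analogue of Ozawa's solidity theorem, which shows that every simple non-nuclear crossed product is tensorially prime. These results also hold for partial actions with clopen domains. Finally, we construct minimal principal almost finite groupoids to which they apply. As a consequence, almost finiteness does not imply $\JS$-stability.
\end{abstract}
\maketitle

\section*{Introduction}

A basic problem about a $C^*$-algebra coming from dynamics is to decide whether it absorbs the Jiang--Su algebra $\JS$. Kerr proposed Matui's almost finiteness \cite{Matui} as the dynamical counterpart of this property \cite{Kerr}. The proposal has been very successful in the presence of amenability. Ma and Wu showed that minimal amenable almost finite groupoids have $\JS$-stable $C^*$-algebras \cite{MW}. The recent work of Glasner and Liu \cite{GL} and of Elek and Tim\'ar \cite{ET} shows that, on the Cantor set, dynamical comparison follows from amenability assumptions alone.

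Neither almost finiteness nor $\JS$-stability refers to amenability, however. Ara, B\"onicke, Bosa and Li \cite{ABBL} and Elek \cite{Elek} found principal almost finite groupoids which are not amenable, and the standard consequences of $\JS$-stability have since been verified for all minimal almost finite groupoids. Their type semigroups are almost unperforated \cite{ABBL}. Their reduced $C^*$-algebras have stable rank one \cite{Suzuki}, real rank zero and strict comparison \cite{ABBL2}, and on the Cantor set they are tracially $\JS$-stable \cite{MW}. To our knowledge, it has remained open whether the word ``tracially'' can be removed.

We show that it cannot. The reason is a general phenomenon: for dynamics with negatively curved orbits, $\JS$-stability \emph{implies} amenability. We work with partial actions with clopen domains, which include all ordinary actions. The class of bi-exact groups contains all hyperbolic groups and their subgroups. Our first main result is the following:

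\begin{thmx}\label{Thm:A}
Let $G$ be the groupoid of a partial action with clopen domains of a countable bi-exact group on a compact metrizable space. If $C_r^*(G)$ is $\JS$-stable, then $G$ is amenable.
\end{thmx}

There is no assumption of freeness, minimality or finite dimension. Combined with a theorem of Gardella, Geffen, Kranz and Naryshkin \cite{GGKN}, this determines exactly which minimal topologically free actions of hyperbolic groups have $\JS$-stable crossed products:

\begin{corx}\label{Cor:B}
Let a non-elementary hyperbolic group $\Gamma$ act minimally and topologically freely on a compact metrizable space $X$. Then the following are equivalent:
\begin{enumerate}
\item $C(X)\rtimes_r\Gamma$ is $\JS$-stable,
\item $C(X)\rtimes_r\Gamma$ is nuclear,
\item $C(X)\rtimes_r\Gamma$ is a Kirchberg algebra satisfying the UCT,
\item the action is amenable.
\end{enumerate}
\end{corx}

The model for Theorem \ref{Thm:A} is the work of Ozawa \cite{Oz06} and of Houdayer and Isono \cite{HI} on central sequences in von Neumann algebras of bi-exact groups. Passing from central sequences to conjugation invariant means goes back to Effros \cite{Effros}. For an ordinary action with an invariant probability measure, these ideas apply directly to the tracial completion. In general they do not: there may be no trace, every trace may generate a hyperfinite algebra, and a norm central sequence need not be centralizing for a non-tracial state. We avoid measures altogether, and obtain an estimate which is uniform over the unit space.

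For free groups we can rule out all tensor decompositions. Call a simple unital $C^*$-algebra \emph{tensorially prime} if it is not the minimal tensor product of two infinite-dimensional $C^*$-algebras.

\begin{thmx}\label{Thm:C}
Let $G$ be the groupoid of a partial action with clopen domains of a countable free group on a compact metrizable space. If $B\subseteq C_r^*(G)$ is a unital $C^*$-subalgebra without finite-dimensional representations, then the inclusion
$$B'\cap C_r^*(G)\longrightarrow C_r^*(G)$$
is a nuclear map. In particular, if $C_r^*(G)$ is simple and not nuclear, then it is tensorially prime.
\end{thmx}

This is a norm version of Ozawa's solidity theorem \cite{Oz04}. The proof adapts Popa's spectral gap argument \cite{Popa}, using the norm continuous deformation of Julg and Valette \cite{JV} and Pytlik and Szwarc \cite{PS}.

In the last section we return to almost finiteness. An ordinary action of a non-amenable group is never almost finite, but a partial action can be:

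\begin{thmx}\label{Thm:D}
To every free minimal action of $\F_2$ on a Cantor set $Y$ one can associate a minimal principal second countable almost finite groupoid $G_Y$, with Cantor unit space and exact reduced $C^*$-algebra, such that the following are equivalent:
\begin{enumerate}
\item $C_r^*(G_Y)$ is $\JS$-stable,
\item $C_r^*(G_Y)$ is not tensorially prime,
\item the action of $\F_2$ on $Y$ is amenable.
\end{enumerate}
In particular, there is a minimal principal almost finite groupoid whose reduced $C^*$-algebra is tensorially prime, and hence not $\JS$-stable.
\end{thmx}

The closest earlier example is the tracially AF algebra of Niu and Wang \cite{NW}, which is not $\JS$-stable and is built from $C^*$-algebras of free groups rather than from a principal groupoid. The idea of placing a non-amenable piece on a negligible part of an almost finite groupoid is taken from \cite{ABBL,Elek}.

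Two limitations should be stated. We prove primeness only for free groups, and not for all hyperbolic groups. Moreover, our results concern the non-amenable side of the subject. They do not settle the main remaining problem on the amenable side, namely whether mean dimension zero implies $\JS$-stability for free minimal actions of every amenable group.

The paper is organized as follows. Section \ref{sec:Prelim} fixes notation and proves an averaging lemma on which both rigidity theorems rest. In section \ref{sec:Z} we extract a form of inner amenability from $\JS$-stability, and deduce Theorem \ref{Thm:A} and Corollary \ref{Cor:B}. Section \ref{sec:Solid} is devoted to Theorem \ref{Thm:C}. In section \ref{sec:AF} we construct the groupoids $G_Y$ and prove Theorem \ref{Thm:D}.

\section{Preliminaries on partial actions and their groupoids}\label{sec:Prelim}

\subsection{Partial actions}
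Let $\Gamma$ be a countable group and $X$ a compact metrizable space. A \emph{partial action} of $\Gamma$ on $X$ is a family of homeomorphisms $\theta_g\colon X_{g^{-1}}\to X_g$ between open subsets of $X$, such that $\theta_e=\mathrm{id}_X$ and $\theta_{gh}$ extends $\theta_g\circ\theta_h$ for all $g,h\in\Gamma$. We often write $gx$ for $\theta_g(x)$. \textbf{In this paper the sets $X_g$ are always assumed to be clopen.} They are allowed to be empty.

The associated groupoid is
$$G=\{(g,x)\in\Gamma\times X\mid x\in X_{g^{-1}}\}.$$
The element $(g,x)$ has source $x$ and range $gx$, and $(h,gx)(g,x)=(hg,x)$. This is a second countable Hausdorff \'etale groupoid with unit space $X$. It is the disjoint union of the compact open bisections $V_g=\{g\}\times X_{g^{-1}}$, and it is principal exactly when the partial action is free. We write $v_g\in C_c(G)$ for the characteristic function of $V_g$.

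For $x\in X$ let $\Gamma_x=\{g\in\Gamma\mid (g,x)\in G\}$. The regular representation $\lambda_x$ of $C_c(G)$ on $\ell^2(\Gamma_x)$ is given by
$$\langle\lambda_x(f)\delta_h,\delta_g\rangle=f(gh^{-1},hx),$$
and $C_r^*(G)$ is the completion of $C_c(G)$ in the norm $\sup_x\norm{\lambda_x(f)}$. For an ordinary action this is $C(X)\rtimes_r\Gamma$. Each $a\in C_r^*(G)$ defines a continuous function
$$a(g,x)=\langle\lambda_x(a)\delta_e,\delta_g\rangle$$
on $G$, which we extend by zero to $\Gamma\times X$. The functionals $a\mapsto a(g,x)$ are contractive, and
\begin{equation}\label{eq:l2}
\sum_{g\in\Gamma}\abs{a(g,x)}^2=\norm{\lambda_x(a)\delta_e}^2\leq\norm{a}^2 .
\end{equation}
If $a$ is unitary, the sum equals $1$. We denote by $a_g\in C(V_g)\subseteq C_r^*(G)$ the restriction of $a$ to $V_g$. On $C(V_g)$, the $C^*$-norm is the supremum norm.

A function $h$ on $G$ is \emph{of positive type} if the matrix $(h(\gamma_i\gamma_j^{-1}))_{i,j}$ is positive whenever $\gamma_1,\dots,\gamma_n\in G$ have the same source. We use the following characterization of amenability.

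\begin{thm}[{\cite{ADR}; see \cite[Theorem 5.6.18]{BO}}]\label{thm:amenable}
For a locally compact Hausdorff \'etale groupoid $G$ the following are equivalent:
\begin{enumerate}
\item $G$ is amenable,
\item there is a net of positive type functions in $C_c(G)$ converging to $1$ uniformly on compact sets,
\item $C_r^*(G)$ is nuclear.
\end{enumerate}
\end{thm}

\subsection{An averaging lemma}
A unitary representation without finite-dimensional subrepresentations is weakly mixing. For the unitary group of a $C^*$-algebra, compactness of the state space makes this uniform over all representations.

\begin{lem}\label{lem:averaging}
Let $B$ be a unital $C^*$-algebra without non-zero finite-dimensional representations, and let $\varepsilon>0$. Then there are unitaries $u_1,\dots,u_N\in B$ such that
$$\frac1N\sum_{i=1}^N\abs{\varphi(u_i)}^2\leq\varepsilon$$
for every linear functional $\varphi$ on $B$ with $\norm{\varphi}\leq1$.
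\end{lem}

\begin{proof}
Let $\Sigma\subseteq B$ be a non-empty finite set of unitaries which is closed under adjoints. For a unital representation $\pi$ of $B$ on $H$, consider the positive contraction
$$T_\Sigma=\frac12+\frac1{2\abs{\Sigma}}\sum_{u\in\Sigma}\pi(u)\otimes\overline{\pi(u)}$$
on $H\otimes\overline H$. Its powers converge strongly to the projection $Q_\Sigma$ onto the vectors fixed by $\pi(u)\otimes\overline{\pi(u)}$ for all $u\in\Sigma$. As $\Sigma$ increases, $Q_\Sigma$ decreases to the projection onto the Hilbert--Schmidt operators commuting with $\pi(B)$. This projection is zero, because a non-zero compact operator in $\pi(B)'$ would yield a finite-dimensional subrepresentation.

For each $n$ there is a list of unitaries $u_1,\dots,u_N\in B$, depending only on $\Sigma$ and $n$, such that $T_\Sigma^n=\frac1N\sum_i\pi(u_i)\otimes\overline{\pi(u_i)}$. If $\xi\in H$ is a unit vector and $\psi$ is the corresponding state on $B$, then
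$$\norm{T_\Sigma^n(\xi\otimes\overline\xi)}^2=\frac1{N^2}\sum_{i,j}\abs{\psi(u_j^*u_i)}^2=:f_{\Sigma,n}(\psi).$$
The functions $f_{\Sigma,n}$ are continuous on the state space of $B$, and they decrease in $n$. Their infimum $f_\Sigma(\psi)=\norm{Q_\Sigma(\xi\otimes\overline\xi)}^2$ is upper semicontinuous, and decreases to zero pointwise as $\Sigma$ increases. By compactness there is $\Sigma$ with $f_\Sigma<\varepsilon^2$ everywhere. By compactness again, there is $n$ with $f_{\Sigma,n}<\varepsilon^2$ everywhere.

Let $u_1,\dots,u_N$ be the list belonging to $\Sigma$ and $n$. Every $\varphi$ with $\norm{\varphi}\leq1$ has the form $\langle\pi(\cdot)\xi,\eta\rangle$ with $\norm{\xi}=1$ and $\norm{\eta}\leq1$. Hence
$$\frac1N\sum_i\abs{\varphi(u_i)}^2=\langle T_\Sigma^n(\xi\otimes\overline\xi),\eta\otimes\overline\eta\rangle\leq\varepsilon.\qedhere$$
\end{proof}

\section{\texorpdfstring{$\JS$}{Z}-stability and amenability}\label{sec:Z}

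In this section $G$ is the groupoid of a partial action of $\Gamma$ on $X$, and $D=C_r^*(G)$. We first show, for an arbitrary group $\Gamma$, that $\JS$-stability of $D$ imposes a topological form of inner amenability. We then use bi-exactness to turn conjugation invariance into translation invariance. The set $\Prob(\Gamma)$ of probability measures on $\Gamma$ carries the $\ell^1$-norm and the left translation action.

\begin{prop}\label{prop:inner}
Suppose that $D$ is $\JS$-stable. Then for every finite set $F\subseteq\Gamma$ and every $\varepsilon>0$ there is a continuous map $m\colon X\to\Prob(\Gamma)$ such that
\begin{enumerate}
\item $m_x(g)<\varepsilon$ for all $x\in X$ and $g\in\Gamma$, and
\item $\sum_{g\in\Gamma}\abs{m_{sx}(sgs^{-1})-m_x(g)}<\varepsilon$ for all $s\in F$ and $x\in X_{s^{-1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D_\omega$ be the norm ultrapower along a free ultrafilter $\omega$ on $\mathbb N$. Since $D\cong D\otimes\JS^{\otimes\infty}$, there is a unital $*$-homomorphism $\iota\colon\JS\to D_\omega\cap D'$. Apply Lemma \ref{lem:averaging} to $\JS$ and $\varepsilon/2$ to get $u_1,\dots,u_N$, and lift each $\iota(u_i)$ to a sequence $(a_i^{(n)})_n$ of unitaries in $D$.

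Any sequence of contractive functionals on $D$ defines a contractive functional on $D_\omega$, and hence one on $\JS$. It follows that
$$\lim_{n\to\omega}\ \sup_{\norm{\varphi}\leq1}\frac1N\sum_i\abs{\varphi(a_i^{(n)})}^2\leq\frac\varepsilon2 .$$
So for a suitable $n$, the unitaries $a_i=a_i^{(n)}$ have the following two properties: the supremum above is less than $\varepsilon$, and $\norm{v_sa_i-a_iv_s}<\varepsilon/4$ for all $s\in F$ and all $i$. Put
$$m_x(g)=\frac1N\sum_{i=1}^N\abs{a_i(g,x)}^2 .$$
By \eqref{eq:l2}, $m_x$ is a probability measure. Each coordinate $m_x(g)$ is continuous in $x$ and the total mass is constant, so $m$ is norm continuous. Condition (1) holds because $a\mapsto a(g,x)$ is contractive.

To check (2), fix $s\in F$, $x\in X_{s^{-1}}$ and $a=a_i$. Define non-negative functions on $\Gamma$ by
$$\alpha(g)=\abs{(av_s)(sg,x)},\qquad\beta(g)=\abs{(v_sa)(sg,x)},\qquad\gamma(g)=\abs{a(g,x)} .$$
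The convolution formula gives $\alpha(g)=\abs{a(sgs^{-1},sx)}$, and shows that $\beta(g)$ is either $\gamma(g)$ or $0$. In particular, $\norm{\alpha}_2=\norm{\gamma}_2=1$ and $\beta\leq\gamma$. By \eqref{eq:l2} we have $\norm{\alpha-\beta}_2<\varepsilon/4$, and so $\norm{\alpha^2-\beta^2}_1<\varepsilon/2$. Moreover,
$$\norm{\gamma^2-\beta^2}_1=1-\norm{\beta}_2^2=\norm{\alpha}_2^2-\norm{\beta}_2^2<\varepsilon/2 .$$
Thus $\norm{\alpha^2-\gamma^2}_1<\varepsilon$, and averaging over $i$ gives (2).
\end{proof}

\begin{defi}[{\cite[Section 15.1]{BO}}]\label{def:biexact}
A countable group $\Gamma$ is \emph{bi-exact} if it is exact and there is a map $\mu\colon\Gamma\to\Prob(\Gamma)$ such that
$$\lim_{g\to\infty}\norm{\mu(sgt)-s\mu(g)}_1=0\qquad\text{for all }s,t\in\Gamma .$$
\end{defi}

Hyperbolic groups are bi-exact, and bi-exactness passes to subgroups \cite{Oz04,Oz06,BO}. In particular, all countable free groups are bi-exact.

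\begin{proof}[Proof of Theorem \ref{Thm:A}]
Let $F\subseteq\Gamma$ be finite and let $\varepsilon>0$. Take $\mu$ as in Definition \ref{def:biexact}, and choose a non-empty finite set $K\subseteq\Gamma$ such that
$$\norm{\mu(sgs^{-1})-s\mu(g)}_1<\varepsilon\qquad\text{for }s\in F\text{ and }g\notin K .$$
Let $m$ be given by Proposition \ref{prop:inner} for $F$ and $\varepsilon/\abs{K}$, so that $m_x(K)<\varepsilon$ for all $x$. Define a continuous map $p\colon X\to\Prob(\Gamma)$ by
$$p_x=\sum_{g\in\Gamma}m_x(g)\,\mu(g) .$$
For $s\in F$ and $x\in X_{s^{-1}}$, we index the sum defining $p_{sx}$ by $sgs^{-1}$ and obtain
\begin{align*}
\norm{p_{sx}-sp_x}_1&\leq\sum_g\abs{m_{sx}(sgs^{-1})-m_x(g)}+\sum_g m_x(g)\norm{\mu(sgs^{-1})-s\mu(g)}_1\\
&\leq\varepsilon+\varepsilon+2m_x(K)\leq4\varepsilon .
\end{align*}
The unit vectors $\xi_x=p_x^{1/2}\in\ell^2(\Gamma)$ depend continuously on $x$. They satisfy $\norm{\xi_{sx}-s\xi_x}_2^2\leq4\varepsilon$, that is, $\langle s\xi_x,\xi_{sx}\rangle\geq1-2\varepsilon$. As $X$ is compact, there is a finite set $L\subseteq\Gamma$ such that $\zeta_x=1_L\xi_x$ is within $\varepsilon$ of $\xi_x$ for every $x$. Set
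$$h(g,x)=\langle g\zeta_x,\zeta_{gx}\rangle,\qquad(g,x)\in G .$$
This function is continuous, and it is supported in the compact set $\bigcup_{g\in LL^{-1}}V_g$. It is of positive type, because
$$h\big((g,x)(k,x)^{-1}\big)=\langle k^{-1}\zeta_{kx},g^{-1}\zeta_{gx}\rangle .$$
Finally, $1-4\varepsilon\leq h\leq1$ on $\bigcup_{s\in F}V_s$. Every compact subset of $G$ lies in such a union, so $G$ is amenable by Theorem \ref{thm:amenable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:B}]
The implication $(1)\Rightarrow(4)$ is Theorem \ref{Thm:A}, and $(2)\Leftrightarrow(4)$ is part of Theorem \ref{thm:amenable}. It is proved in \cite{GGKN} that an amenable, minimal and topologically free action of a non-amenable hyperbolic group on a compact metrizable space has a UCT Kirchberg algebra as its crossed product. This is $(4)\Rightarrow(3)$. Finally, Kirchberg algebras absorb $\mathcal O_\infty$ \cite{KP}, and therefore $\JS$, which gives $(3)\Rightarrow(1)$.
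\end{proof}

\begin{rem}
Some hypothesis on the group is needed. Let $\F_2$ act on its profinite completion, and let $\Z$ act by an odometer. The product action of $\F_2\times\Z$ is free, minimal and not amenable. Its crossed product has a Bunce--Deddens algebra as a tensor factor, so it is $\JS$-stable.
\end{rem}

\begin{rem}
In the proof of Proposition \ref{prop:inner}, $\JS$ can be replaced by any unital $C^*$-algebra without finite-dimensional representations which maps unitally to $D_\omega\cap D'$. Hence, for a non-amenable partial action of a bi-exact group, the central sequence algebra $D_\omega\cap D'$ has a finite-dimensional representation.
\end{rem}

\section{Relative commutants and primeness}\label{sec:Solid}

The goal of this section is Theorem \ref{Thm:C}. Every countable free group embeds in $\F_2$. A partial action of a subgroup extends to the ambient group by taking the remaining domains to be empty, and this does not change the groupoid. We may therefore assume that $\Gamma$ is free on a \emph{finite} set $\mathfrak B$. We write $\abs{g}$ for the word length, and again put $D=C_r^*(G)$.

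\subsection{A deformation}
Let $\pi$ be a unitary representation of $\Gamma$ on a Hilbert space $\cK$. The formula
$$\Delta_\pi(f)=\pi(g)\otimes f,\qquad f\in C(V_g),$$
defines a $*$-homomorphism on $C_c(G)$. The unitary $\eta\otimes\delta_h\mapsto\pi(h)\eta\otimes\delta_h$ of $\cK\otimes\ell^2(\Gamma_x)$ conjugates $1\otimes\lambda_x$ to $(\mathrm{id}\otimes\lambda_x)\circ\Delta_\pi$. Hence $\Delta_\pi$ extends to a unital $*$-homomorphism
$$\Delta_\pi\colon D\to\mathcal B(\cK)\otimes_{\min}D .$$
We let the target act on the Hilbert $D$-module $\cK\otimes D$, whose inner product is linear in the second variable.

Regard $(g,b)\in\Gamma\times\mathfrak B$ as the edge between $g$ and $gb$ in the Cayley tree, and let $\sigma$ be the representation of $\Gamma$ on $\ell^2(\Gamma\times\mathfrak B)$ by left translation.

\begin{lem}\label{lem:nuclear}
Let $\eta_1,\dots,\eta_N\in\ell^2(\Gamma\times\mathfrak B)\otimes D$ satisfy $\sum_i\langle\eta_i,\eta_i\rangle\leq1$. Then the completely positive contraction
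$$\Psi\colon D\to D,\qquad\Psi(a)=\sum_i\langle\eta_i,\Delta_\sigma(a)\eta_i\rangle,$$
is nuclear.
\end{lem}

\begin{proof}
Norm limits of nuclear maps are nuclear. We may thus assume that all $\eta_i$ are supported in $L\times\mathfrak B$ for a finite set $L\subseteq\Gamma$. Then
$$\Psi(a)=\sum_{i}\sum_{b\in\mathfrak B}\sum_{g,h\in L}\eta_i(g,b)^*\,a_{gh^{-1}}\,\eta_i(h,b) .$$
So $\Psi$ is the composition of the map $a\mapsto(a_{gh^{-1}})_{g,h\in L}$ with a completely positive contraction $M_L(D)\to D$. The first map is a compression of $\Delta_\sigma$, so it is unital and completely positive. Its values lie in the $C^*$-subalgebra
$$N_L=\{(c_{g,h})\in M_L(D)\mid c_{g,h}\in C(V_{gh^{-1}})\} .$$
The unit of $N_L$ is a sum of $\abs{L}$ projections, each of which cuts out the commutative corner $C(X)$. Hence the irreducible representations of $N_L$ have dimension at most $\abs{L}$, and $N_L$ is nuclear.
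\end{proof}

We now recall the deformation of \cite{JV,PS} in a form suited to our purpose. Let
$$\cK=\mathbb C\xi\oplus\ell^2(\Gamma\times\mathfrak B),\qquad\pi_1=1\oplus\sigma,$$
where $\xi$ is a unit vector. For $0<r\leq1$ and $b\in\mathfrak B$, let $R_{r,b}$ be the rotation of the plane spanned by $\xi$ and $\delta_{(e,b)}$ with
$$R_{r,b}\,\xi=r\xi+\sqrt{1-r^2}\,\delta_{(e,b)},$$
extended by the identity on the orthogonal complement. Since $\Gamma$ is free, there is a unitary representation $\pi_r$ with $\pi_r(b)=R_{r,b}\,\pi_1(b)$ for $b\in\mathfrak B$. Write $\Delta_r=\Delta_{\pi_r}$.

\begin{lem}\label{lem:deformation}
We have $\langle\pi_r(g)\xi,\xi\rangle=r^{\abs{g}}$ for all $g\in\Gamma$. Moreover,
$$\lim_{r\to1}\norm{\Delta_r(a)-\Delta_1(a)}=0\qquad\text{for all }a\in D .$$
\end{lem}

\begin{proof}
We show by induction on $\abs{g}$ that $\pi_r(g)\xi-r^{\abs{g}}\xi$ is supported on the edges of the geodesic $[e,g]$. Suppose that this holds for $g$, and let $b\in\mathfrak B$.

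If $bg$ is reduced, then $\pi_1(b)$ moves the support to $[b,bg]$, which does not contain the edge $(e,b)$. So $R_{r,b}$ only multiplies the coefficient of $\xi$ by $r$ and adds a term at $(e,b)$.

If $b^{-1}g$ is reduced, then $[e,g]$ does not contain $(e,b)$. So $R_{r,b}^{-1}$ only multiplies the coefficient of $\xi$ by $r$ and adds a term at $(e,b)$. After that, $\pi_1(b^{-1})$ moves the support into $[e,b^{-1}g]$. This completes the induction.

For the second statement, note that $\norm{\pi_r(g)-\pi_1(g)}\to0$ for each $g$. This gives the claim for $a\in C_c(G)$, and the general case follows by density.
\end{proof}

For $a\in D$ put
$$M_r(a)=\langle\xi\otimes1,\Delta_r(a)(\xi\otimes1)\rangle\in D .$$
Then $M_1=\mathrm{id}$, and $M_r(f)=r^{\abs{g}}f$ for $f\in C(V_g)$. The next lemma says that for $r<1$ this map almost annihilates the unitaries provided by Lemma \ref{lem:averaging}. The bound on radial projections in its proof is the standard one for trees, see \cite[Section 12.3]{BO}.

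\begin{lem}\label{lem:small}
Let $B\subseteq D$ be a unital $C^*$-subalgebra without finite-dimensional representations, and let $0<r<1$ and $\delta>0$. Then there are unitaries $u_1,\dots,u_N\in B$ such that
$$\Big\lVert\frac1N\sum_{i=1}^N M_r(u_i)^*M_r(u_i)\Big\rVert\leq\delta^2 .$$
\end{lem}

\begin{proof}
Let $P_k(a)=\sum_{\abs{g}=k}a_g$. We first check that $\norm{P_k}_{cb}\leq2k$ for $k\geq1$. In each representation $\lambda_x$, the map $P_k$ is Schur multiplication by the characteristic function of $\{(g,h)\mid d(g,h)=k\}$, where $d(g,h)=\abs{gh^{-1}}$. This is the metric of a tree with vertex set $\Gamma$. Fix an end of that tree, and let $g[j]$ be the vertex at distance $j$ from $g$ on the ray from $g$ to this end. The kernel
$$q_k(g,h)=\sum_{j=0}^k\langle\delta_{g[j]},\delta_{h[k-j]}\rangle$$
equals $1$ if $d(g,h)\in\{k,k-2,k-4,\dots\}$, and $0$ otherwise. Each summand is a completely contractive Schur multiplier, and $P_k$ corresponds to $q_k-q_{k-2}$, with $q_{-1}=0$. The bound follows. In particular, $M_r=\sum_kr^kP_k$, with convergence in the completely bounded norm.

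Choose $l$ with $\sum_{k>l}2kr^k\leq\delta/2$, and let $n$ be the number of $g\in\Gamma$ with $\abs{g}\leq l$. Take $u_1,\dots,u_N\in B$ from Lemma \ref{lem:averaging} with $\varepsilon=(\delta/2n)^2$. Let $u\in M_{N,1}(D)$ be the column with entries $u_i/\sqrt N$, which has norm one. For $g\in\Gamma$, the column $u_g$ with entries $(u_i)_g/\sqrt N$ satisfies
$$\norm{u_g}^2=\sup_{x\in X}\frac1N\sum_i\abs{u_i(g,x)}^2\leq\varepsilon .$$
Applying $M_r$ entrywise, we get
$$\norm{M_r(u)}\leq\sum_{\abs{g}\leq l}\norm{u_g}+\sum_{k>l}2kr^k\leq\delta,$$
which is the assertion.
\end{proof}

\subsection{Solidity and primeness}
We can now put the three lemmas together.

\begin{proof}[Proof of Theorem \ref{Thm:C}]
Let $\mathcal F\subseteq B'\cap D$ be a finite set of contractions, and let $0<\delta<1$. By Lemma \ref{lem:deformation} there is $r<1$ with $\norm{\Delta_r(a)-\Delta_1(a)}\leq\delta$ for all $a\in\mathcal F$. Choose $u_1,\dots,u_N\in B$ as in Lemma \ref{lem:small}, and put
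$$\zeta_i=N^{-1/2}\Delta_r(u_i)(\xi\otimes1),\qquad\Phi(a)=\sum_{i=1}^N\langle\zeta_i,\Delta_1(a)\zeta_i\rangle .$$
Note that $\sum_i\langle\zeta_i,\zeta_i\rangle=1$.

Let $a\in\mathcal F$. The element $\Delta_r(u_i)^*\Delta_1(a)\Delta_r(u_i)$ is within $\delta$ of $\Delta_r(u_i^*au_i)=\Delta_r(a)$, and hence within $2\delta$ of $\Delta_1(a)$. Since $\langle\xi\otimes1,\Delta_1(a)(\xi\otimes1)\rangle=a$, it follows that
$$\norm{\Phi(a)-a}\leq2\delta .$$

On the other hand, we can write $\zeta_i=\xi\otimes N^{-1/2}M_r(u_i)+\eta_i$ with $\eta_i\in\ell^2(\Gamma\times\mathfrak B)\otimes D$. As $\pi_1=1\oplus\sigma$, this gives
$$\Phi(a)=\frac1N\sum_iM_r(u_i)^*\,a\,M_r(u_i)+\sum_i\langle\eta_i,\Delta_\sigma(a)\eta_i\rangle .$$
The first sum has norm at most $\delta^2$. The second sum is $\Psi(a)$, where $\Psi$ is a nuclear completely positive contraction by Lemma \ref{lem:nuclear}. Therefore $\norm{\Psi(a)-a}\leq3\delta$ for all $a\in\mathcal F$. So the inclusion of $B'\cap D$ in $D$ is a point-norm limit of nuclear maps, and is nuclear.

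For the last statement, suppose that $D\cong A\otimes_{\min}B$ is simple, with $A$ and $B$ infinite-dimensional. Then $A$ and $B$ are simple and unital, so they have no finite-dimensional representations. By the first part, the inclusion $A\to D$ is nuclear. Composing it with the slice map $D\to A$ given by a state on $B$, we see that $A$ is nuclear. By symmetry $B$ is nuclear, and hence so is $D$.
\end{proof}

\begin{exam}
Let $\Gamma$ be a countable dense free subgroup of $\mathrm{PSL}_2(\mathbb R)$, acting on the circle $S^1$ by projective transformations. This is a topologically free strong boundary action, so $C(S^1)\rtimes_r\Gamma$ is simple and purely infinite \cite{LS}. The action is not amenable \cite{CG}. By Theorem \ref{Thm:C}, the crossed product is tensorially prime. In particular, it does not absorb $\mathcal O_\infty$.
\end{exam}

\section{Almost finite groupoids}\label{sec:AF}

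In this section we construct almost finite groupoids from partial actions of a free group. The orbits are trees assembled from finite tiles. Each tile has at most four loose ends, which gives almost finiteness. At a single point these loose ends are never used up, and there they carry a copy of $\F_2$.

\begin{defi}[{\cite[Definition 6.2]{Matui}}]
An ample groupoid $G$ with compact unit space is \emph{almost finite} if the following holds. For every compact set $C\subseteq G$ and every $\varepsilon>0$, there is a compact open principal subgroupoid $K\subseteq G$ containing $G^{(0)}$ such that
$$\abs{CKp\setminus Kp}<\varepsilon\abs{Kp}\qquad\text{for all }p\in G^{(0)} .$$
\end{defi}

Ma and Wu \cite{MW} proved that a minimal amenable second countable almost finite groupoid with infinite unit space has a $\JS$-stable $C^*$-algebra. Together with Theorem \ref{Thm:A}, this gives:

\begin{cor}\label{cor:AF}
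Let $G$ be the groupoid of a minimal partial action of a bi-exact group on the Cantor set, and assume that $G$ is almost finite. Then $C_r^*(G)$ is $\JS$-stable if and only if $G$ is amenable.
\end{cor}

It remains to show that the non-amenable case occurs.

\subsection{The construction}
Let $s_1,s_2$ be free generators of $\F_2$, and put $S=\{s_1^{\pm1},s_2^{\pm1}\}$. There will be five \emph{types} of tiles, indexed by $\tau\in\{*\}\cup S$. Each type has a set of \emph{ports}, namely
$$P(*)=S\qquad\text{and}\qquad P(s)=\{s\}\quad(s\in S).$$
Let $\F$ be the free group on $s_1$, $s_2$ and new letters $z_{n,\tau}$, one for each $n\geq0$ and each type $\tau$.

We define finite rooted trees $T_n^\tau$, the \emph{tiles of level $n$}, whose oriented edges are labelled by the generators of $\F$ and their inverses. Reversing an edge inverts its label. Each $T_0^\tau$ is a single vertex. To \emph{cap} a copy of $T_n^*$ at $s\in S$ means to take a new copy of $T_n^{s^{-1}}$ and to add an edge labelled $s$ from the root of the former to the root of the latter. The tile $T_{n+1}^\tau$ is made as follows:
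\begin{enumerate}
\item Take a copy of $T_n^*$, called the \emph{central} copy, and cap it at every $s\in S\setminus P(\tau)$. Its root is the root of $T_{n+1}^\tau$.
\item Take a second copy of $T_n^*$, and cap it at every $s\in S$.
\item Add an edge labelled $z_{n,\tau}$ from the root of the central copy to the root of the second copy.
\end{enumerate}
Every tile of level $n+1$ contains a copy of every tile of level $n$, and $\abs{T_n^\tau}\geq6^n$.

Let $W_n$ be the disjoint union of the vertex sets of the five tiles of level $n$. Each vertex of $W_{n+1}$ lies in a unique copy of a tile of level $n$, and this defines a surjection $W_{n+1}\to W_n$. Let $X=\varprojlim W_n$, and write its points as $x=(x_n)_n$. The root of every tile of level $n+1$ maps to the root of $T_n^*$. So there is exactly one point $x^*\in X$ all of whose coordinates are roots. The sets
$$N_n=\{x\in X\mid x_n\text{ is the root of }T_n^*\}$$
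form a neighbourhood base at $x^*$.

For $s\in S$, let $U_s$ be the clopen set of those $x$ for which $x_0$ has type $*$ or $s$. An induction on $n$ shows the following.
\begin{itemize}
\item No vertex has two outgoing edges with the same label.
\item If $x\notin U_s$, then $x_n$ has no outgoing edge labelled $s$.
\item If $x\in U_s$, then exactly one of the following holds: $x_n$ has an outgoing edge labelled $s$, or $x_n$ is the root of a tile $T_n^\tau$ with $s\in P(\tau)$.
\end{itemize}

Let $u,v\in W_n$ lie in the same tile. If $x_n=u$, then each $x_m$ with $m\geq n$ lies in a copy of that tile, and we can replace $x_m$ by the vertex corresponding to $v$ in the same copy. This defines a homeomorphism $x\mapsto x^v$ from $\{x\mid x_n=u\}$ onto $\{x\mid x_n=v\}$. If for some $n$ there is an edge labelled $\ell$ from $x_n$ to $v$, we put
$$\theta_\ell(x)=x^v .$$
This does not depend on $n$. For $\ell=z_{n,\tau}^{\pm1}$, it defines a homeomorphism between two clopen sets, both determined by the coordinate $x_{n+1}$. For $\ell=s\in S$, it defines $\theta_s$ on $U_s\setminus\{x^*\}$, and we complete the definition by setting
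$$\theta_s(x^*)=x^* .$$

\begin{lem}
For every $s\in S$, the map $\theta_s\colon U_s\to U_{s^{-1}}$ is a homeomorphism with inverse $\theta_{s^{-1}}$.
\end{lem}

\begin{proof}
The two maps are mutually inverse, and they are continuous away from $x^*$. Let $x\in N_{n+1}\setminus\{x^*\}$. Then $x_{n+1}$ has no outgoing edge labelled $s$. So the edge defining $\theta_s(x)$ is added in the construction of a tile of level $m+1$, for some $m\geq n+1$, and it joins the roots of two tiles of level $m$. Thus $\theta_s(x)_m$ is a root, and $\theta_s(x)\in N_{m-1}\subseteq N_n$. This proves continuity at $x^*$.
\end{proof}

Composing these maps along reduced words, we obtain a partial action $\theta$ of $\F$ on $X$ with clopen domains. It is minimal. Indeed, every tile of level $n+1$ is connected and contains all tiles of level $n$, so every orbit meets every set of the form $\{x\mid x_n=v\}$.

Now let $\F_2$ act freely and minimally on a Cantor set $Y$. Let $\rho\colon\F\to\F_2$ be the retraction which sends every $z_{n,\tau}$ to $e$. We define $G_Y$ to be the groupoid of the partial action
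$$w(x,y)=(\theta_w(x),\rho(w)y)$$
of $\F$ on the Cantor set $X\times Y$.

\subsection{Properties}
We check in turn that $G_Y$ is principal, minimal and almost finite, and then decide when it is amenable.

\begin{lem}\label{lem:principal}
The stabilizer of $x^*$ in $\F$ is $\F_2$. The groupoid $G_Y$ is principal and minimal.
\end{lem}

\begin{proof}
A reduced word $w$ and a point $x$ in the domain of $\theta_w$ determine a walk in $X$, with one step for each letter. Call a step \emph{exceptional} if it applies a letter of $S$ at $x^*$. If a walk has no exceptional steps, then for large $n$ it follows a path without backtracking in a tile of level $n$. Tiles are trees, so such a walk is closed only if it is empty.

Suppose that $\theta_w(x^*)=x^*$. Every maximal run of non-exceptional steps begins and ends at $x^*$, and is therefore empty. Hence $w\in\F_2$, which proves the first claim.

Now suppose that $\theta_w(x)=x$ with $w\neq e$. The walk has an exceptional step, so $x=\theta_t(x^*)$ for some $t\in\F$. Then $t^{-1}wt$ is a non-trivial element of $\F_2$, and so $\rho(w)\neq e$. As $\F_2$ acts freely on $Y$, the element $w$ fixes no point $(x,y)$. Thus $G_Y$ is principal.

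Let $Z\subseteq X\times Y$ be non-empty, closed and invariant. Its projection to $X$ has the same properties, so $Z$ contains a point $(x^*,y)$. Since $\F_2$ fixes $x^*$ and acts minimally on $Y$, we get $\{x^*\}\times Y\subseteq Z$. Hence $Z$ contains $O\times Y$, where $O$ is the orbit of $x^*$. This set is dense, so $Z=X\times Y$.
\end{proof}

For vertices $u,v$ of the same tile of level $n$, let $w_{v,u}\in\F$ be the word read along the path from $u$ to $v$, with the first edge as the rightmost letter. Put
$$K_n=\{(w_{v,u},(x,y))\mid u,v\in W_n\text{ lie in the same tile},\ x_n=u,\ y\in Y\} .$$
Since tiles are trees, $K_n$ is a compact open principal subgroupoid of $G_Y$ which contains all units. Moreover, $K_n\subseteq K_{n+1}$.

\begin{lem}\label{lem:AF}
The groupoid $G_Y$ is almost finite.
\end{lem}

\begin{proof}
Let $C\subseteq G_Y$ be compact. Then $C\subseteq\bigcup_{w\in\Omega}V_w$ for a finite set $\Omega\subseteq\F$. Let $n$ be larger than every $m$ for which a letter $z_{m,\tau}^{\pm1}$ occurs in a word of $\Omega$. Fix a unit $p=(x,y)$. The elements of $K_np$ correspond to the vertices $v$ of the tile containing $x_n$, so $\abs{K_np}\geq6^n$.

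An element of $CK_np\setminus K_np$ is determined by such a vertex $v$ and a word $w\in\Omega$. Moreover, the walk labelled $w$ which starts at $x^v$ cannot consist entirely of edges of this tile. Consider its first step which is not such an edge. By the choice of $n$, that step applies a letter of $S$, and so it starts at the root of the tile. The vertex $v$ can therefore be recovered from $w$ and the position of this step in $w$. It follows that
$$\frac{\abs{CK_np\setminus K_np}}{\abs{K_np}}\leq6^{-n}\sum_{w\in\Omega}\abs{w} .$$
The right hand side does not depend on $p$, and it tends to zero as $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:amenable}
The groupoid $G_Y$ is amenable if and only if the action of $\F_2$ on $Y$ is amenable.
\end{lem}

\begin{proof}
By Lemma \ref{lem:principal}, the restriction of $G_Y$ to the closed set $\{x^*\}\times Y$ is the transformation groupoid $\F_2\ltimes Y$. Compactly supported functions of positive type on $G_Y$ restrict to such functions on $\F_2\ltimes Y$. So if $G_Y$ is amenable, then so is the action on $Y$, by Theorem \ref{thm:amenable}.

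Conversely, assume that the action on $Y$ is amenable, and let $O$ be the orbit of $x^*$. Over the invariant Borel set $(X\setminus O)\times Y$ there are no exceptional steps, so there $G_Y$ is the increasing union of the finite equivalence relations $K_n$. Over $O\times Y$, it is Borel isomorphic to the product of $\F_2\ltimes Y$ and the full equivalence relation on the countable set $O$. Hence $G_Y$ is amenable with respect to every quasi-invariant measure. For second countable \'etale groupoids this implies amenability \cite[Theorem 3.3.7]{ADR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:D}]
By Lemmas \ref{lem:principal} and \ref{lem:AF}, $G_Y$ is minimal, principal and almost finite. In particular, $C_r^*(G_Y)$ is simple and infinite-dimensional. It is exact, being a reduced partial crossed product of a commutative $C^*$-algebra by an exact group \cite[Section 25]{Exel}.

The implication $(1)\Rightarrow(2)$ is clear. If (2) holds, then $C_r^*(G_Y)$ is nuclear by Theorem \ref{Thm:C}, and (3) follows from Theorem \ref{thm:amenable} and Lemma \ref{lem:amenable}. Finally, $(3)\Rightarrow(1)$ follows from Lemma \ref{lem:amenable} and Corollary \ref{cor:AF}.

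For the last statement, let $Y$ be the profinite completion of $\F_2$. The translation action is free and minimal, and it preserves the Haar measure. Since $\F_2$ is not amenable, neither is this action.
\end{proof}

\begin{rem}
The set $O$ is infinite, so $O\times Y$ is null for every invariant probability measure of $G_Y$. Off this set, $G_Y$ agrees with the AF groupoid $\bigcup_nK_n$. By \cite{ABBL}, the type semigroup of $G_Y$ is cancellative and almost unperforated for every choice of $Y$, and $G_Y$ has dynamical comparison. Thus whether $C_r^*(G_Y)$ is $\JS$-stable is decided on a set which no invariant measure sees, and none of these regularity properties detects the difference.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ADR} C.~Anantharaman-Delaroche and J.~Renault, \emph{Amenable groupoids}, Monographies de L'Enseignement Math\'ematique 36, Geneva, 2000.

\bibitem{ABBL} P.~Ara, C.~B\"onicke, J.~Bosa and K.~Li, \emph{The type semigroup, comparison and almost finiteness for ample groupoids}, arXiv:2001.00376.

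\bibitem{ABBL2} P.~Ara, C.~B\"onicke, J.~Bosa and K.~Li, \emph{Strict comparison for $C^*$-algebras arising from almost finite groupoids}, arXiv:2002.12221.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem{CG} Y.~Carri\`ere and \'E.~Ghys, \emph{Relations d'\'equivalence moyennables sur les groupes de Lie}, C. R. Acad. Sci. Paris S\'er. I Math. 300 (1985), 677--680.

\bibitem{Effros} E.~G.~Effros, \emph{Property $\Gamma$ and inner amenability}, Proc. Amer. Math. Soc. 47 (1975), 483--486.

\bibitem{Elek} G.~Elek, \emph{Qualitative graph limit theory. Cantor dynamical systems and constant-time distributed algorithms}, arXiv:1812.07511.

\bibitem{ET} G.~Elek and \'A.~Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

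\bibitem{Exel} R.~Exel, \emph{Partial dynamical systems, Fell bundles and applications}, Mathematical Surveys and Monographs 224, Amer. Math. Soc., 2017.

\bibitem{GGKN} E.~Gardella, S.~Geffen, J.~Kranz and P.~Naryshkin, \emph{Classifiability of crossed products by nonamenable groups}, J. Reine Angew. Math. 797 (2023), 285--312.

\bibitem{GL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{HI} C.~Houdayer and Y.~Isono, \emph{Bi-exact groups, strongly ergodic actions and group measure space type III factors with no central sequence}, Comm. Math. Phys. 348 (2016), 991--1015.

\bibitem{JV} P.~Julg and A.~Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. 58 (1984), 194--215.

\bibitem{Kerr} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020), 3697--3745.

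\bibitem{KP} E.~Kirchberg and N.~C.~Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. 525 (2000), 17--53.

\bibitem{LS} M.~Laca and J.~Spielberg, \emph{Purely infinite $C^*$-algebras from boundary actions of discrete groups}, J. Reine Angew. Math. 480 (1996), 125--139.

\bibitem{MW} X.~Ma and J.~Wu, \emph{Almost elementary \'etale groupoids}, arXiv:2011.01182.

\bibitem{Matui} H.~Matui, \emph{Homology and topological full groups of \'etale groupoids on totally disconnected spaces}, Proc. London Math. Soc. 104 (2012), 27--56.

\bibitem{NW} Z.~Niu and Q.~Wang, \emph{A tracially AF algebra which is not $\JS$-absorbing}, arXiv:1902.03325.

\bibitem{Oz04} N.~Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem{Oz06} N.~Ozawa, \emph{A Kurosh-type theorem for type $\mathrm{II}_1$ factors}, Int. Math. Res. Not. (2006), Art. ID 97560.

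\bibitem{Popa} S.~Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007), Art. ID rnm036.

\bibitem{PS} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986), 287--309.

\bibitem{Suzuki} Y.~Suzuki, \emph{Almost finiteness for general \'etale groupoids and its applications to stable rank of crossed products}, Int. Math. Res. Not. (2020), 6007--6041.

\end{thebibliography}

\end{document}
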